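# Exact controllability of the Boussinesq system by heating a small part of the wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boussinesq system with no-slip walls is locally exactly controllable to every smooth trajectory, in arbitrarily short time, when the only control is the temperature of an arbitrarily small open part of the boundary. In dimension three, this holds for every bounded smooth domain and all values of the viscosity and the diffusivity. In dimension two, we exclude only the case of a vertical heater at Prandtl number one.

The linearized system need not even be approximately controllable, so the proof relies on the nonlinear terms. Rapid thermal waves on the wall create a thin layer whose mean fluxes act on the fluid like a prescribed boundary velocity. We realize any such velocity with a polynomial loss and remove the error by a time iteration. Data at distance $\varepsilon$ from the target are controlled at cost $\varepsilon^\alpha$ for any $\alpha<1/2$, and the threshold $1/2$ is sharp. Around the state of rest, data of size $\exp(-C/T)$ are controlled in time $T$.

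## 1. Introduction

### 1.1. Motivation

Convection in a closed container is usually driven by heating or cooling its walls. It is natural to ask whether this action alone can bring the fluid exactly to a prescribed regime.

Let $\Omega\subset\mathbb R^N$, $N\in\{2,3\}$, be a bounded connected domain with smooth boundary, and let $\Gamma_0\subset\partial\Omega$ be nonempty and open. We consider

$$
\begin{cases}
y_t-\nu\Delta y+(y\cdot\nabla)y+\nabla p=\theta e_N&\text{in }(0,T)\times\Omega,\\
\theta_t-\kappa\Delta\theta+y\cdot\nabla\theta=0&\text{in }(0,T)\times\Omega,\\
\nabla\cdot y=0&\text{in }(0,T)\times\Omega,\\
y=0,\quad\theta=\bar\theta+h&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y^0,\quad\theta(0)=\theta^0&\text{in }\Omega.
\end{cases}\tag{1.1}
$$

Here $\nu,\kappa>0$, the vector $e_N$ is vertical, and the scalar control $h$ is supported in $\Gamma_0$.

The *target* $(\bar y,\bar\theta)\in C^\infty([0,1]\times\overline\Omega)$ is any solution of the first three equations with $\bar y=0$ on $\partial\Omega$. Its wall temperature is arbitrary. It may therefore be the zero state, a conduction state at any Rayleigh number, or a steady or unsteady convective flow. We look for $h$ such that

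$$
y(T)=\bar y(T),\qquad\theta(T)=\bar\theta(T).\tag{1.2}
$$

### 1.2. A boundary layer point of view

With $N+1$ interior controls, local exact controllability to trajectories was proved in [Gue06]. The number of controls was lowered to $N-1$ in [FCGIP06, Car12], under restrictions on the control region or on the target. Recently, Hernández-Santamaría [HS26] obtained null controllability with $N-1$ interior controls at cost $\exp(C/T)$. In dimension three, all these results need a force in the momentum equation. For the Navier–Stokes system, Coron and Lissy [CL14] reach rest with one interior scalar force. Global approximate controllability by an interior heat source in a strip is known in two planar geometries [NR24, Ris24].

Less is known when the control is the wall temperature. Le Balc'h [LB19] studies approximate controllability of the linearized system in a planar channel. The stabilization theorem of [LPT22] supplements the wall temperature with an interior force. We know of no published exact controllability result for (1.1).

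Two obstacles stand in the way. First, the arguments of [FCGIP06, Car12, HS26] recover the vertical adjoint velocity from the adjoint heat equation inside the control region. This step is unavailable for a boundary control. Second, the linear test can fail. In a ball of $\mathbb R^3$, the swirling Stokes modes have no vertical component, and buoyancy does not act on them at first order.

We use a nonlinear effect known in fluid mechanics as the *moving flame*: a temperature wave travelling along a wall drives a mean flow [Ste59, Dav67, RZSS21]. For short waves, this effect is confined to a thin layer and can be prescribed point by point.

### 1.3. Main result

The space $\mathbf V$ consists of the divergence-free fields in $H^1_0(\Omega)^N$.

**Theorem 1.1.** *Let $N\in\{2,3\}$ and $\nu,\kappa>0$. If $N=2$ and $\nu=\kappa$, assume that $\Gamma_0$ has a non-vertical tangent at some point. Let $(\bar y,\bar\theta)$ be a target. Set $q=1$ if $(\bar y,\bar\theta)=(0,0)$, and $q=6$ otherwise.*

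*For every $m\in\mathbb N$ and $\alpha\in(0,1/2)$, there exists $C>0$ with the following property. Let $T\in(0,1]$, and suppose that $(y^0-\bar y(0),\theta^0-\bar\theta(0))$ belongs to $\mathbf V\times H_0^1(\Omega)$ and has norm*

$$
\varepsilon\le\exp(-C/T^q).
$$

*Then there is a control $h\in C^m([0,T]\times\partial\Omega)$, supported in $[0,T]\times\Gamma_0$, with*

$$
\|h\|_{C^m}\le\varepsilon^\alpha,
$$

*such that (1.1) has a solution in $C([0,T];H^1)\cap L^2(0,T;H^2)$ satisfying (1.2).*

Solutions in this class are unique, by the usual energy estimate.

**Remark 1.2.** In a ball of $\mathbb R^3$, some data of size $\varepsilon$ require $\|h\|_{L^\infty}\ge c\,\varepsilon^{1/2}$, even if the whole wall is heated. See Proposition 6.2.

**Remark 1.3.** Consider a Leray solution with zero wall temperature. The energy inequalities give $\int_0^\infty(\|\nabla y\|_{L^2}^2+\|\nabla\theta\|_{L^2}^2)\,dt<\infty$, so the solution is arbitrarily small in $\mathbf V\times H^1_0$ at suitable times. Hence every finite-energy state can be brought exactly to rest in finite time by heating $\Gamma_0$.

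**Remark 1.4.** In the excluded planar case, the coefficient (4.6) below vanishes. We do not know whether the theorem remains true there.

### 1.4. Strategy of the proof

We first observe the adjoint linearized system through three boundary traces: the normal derivative $\sigma_0$ of its temperature, and the first two normal derivatives $\sigma_1,\sigma_2$ of its velocity. A linear use of the control reaches only $\sigma_0$.

We then impose waves of wavelength $\mu^{-1}$ and period of order $\mu^{-2}$ on the wall. Their mean momentum and heat fluxes pair with $\sigma_1$ and $\sigma_2$. These fluxes are quadratic in the amplitude, so their signs are not free. An explicit computation shows that they nevertheless positively span the tangent space. One family of waves produces the required action on $\sigma_2$. A much faster family produces the action on $\sigma_1$ and cancels the side effects of the first.

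This gives a second-order control with error $\lambda^{-2}$ and cost polynomial in $\lambda$. Taking $\lambda=\varepsilon^{-\delta}$ reduces a deviation $\varepsilon$ to $\varepsilon^{1+\delta}$, and we iterate on shrinking time intervals.

Several ideas are borrowed. The Carleman argument follows [FI96, FCGIP04]. Power series expansions and fast oscillations were used for control in [CC04] and [AS05]. The choice of amplitudes comes from convex integration [Nas54, DLS13]. The time iteration is a variant of [LTT13, Mar26], as used in [HS26].

### 1.5. Outline

Section 2 fixes the notation. Section 3 proves the observability estimate, and Section 4 computes the effect of one wave. Section 5 constructs the second-order control. Section 6 treats the nonlinear system.

## 2. Functional setting, notation, and well-posedness results

### 2.1. Spaces and operators

Let $\mathbf H$ be the closure of $\mathbf V$ in $L^2(\Omega)^N$, and set $\mathbb X^0=\mathbf H\times L^2(\Omega)$ and $\mathbb X^1=\mathbf V\times H_0^1(\Omega)$.

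Near the wall we use coordinates $(x',z)$, where $z$ is the distance to $\partial\Omega$ and $x'$ is the nearest boundary point. The inward normal is $n=\nabla z$. We write $v=v^{\tan}+v_nn$, and $\nabla_\Gamma$ denotes the tangential gradient. Vector fields are differentiated in Cartesian components.

We work on an arbitrary subinterval of $[0,1]$ of length $\tau$, relabelled $[0,\tau]$. Constants never depend on this subinterval. We set

$$
\mathcal E=C([0,\tau];H^1)\cap L^2(0,\tau;H^2),\qquad
\mathcal H^l=\bigcap_{j=0}^lH^j(0,\tau;H^{2l-2j}).
$$

For $U=(u,\vartheta)$ and $U'=(u',\vartheta')$, define

$$
\mathcal LU=\begin{pmatrix}u_t-\nu\Delta u+(\bar y\cdot\nabla)u+(u\cdot\nabla)\bar y-\vartheta e_N\\
\vartheta_t-\kappa\Delta\vartheta+\bar y\cdot\nabla\vartheta+u\cdot\nabla\bar\theta\end{pmatrix},
\qquad
\mathcal B(U,U')=\begin{pmatrix}(u\cdot\nabla)u'\\u\cdot\nabla\vartheta'\end{pmatrix}.
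$$

An equation $\mathcal LU=f$ is understood modulo a pressure gradient, and includes the conditions $\nabla\cdot u=0$ and $u|_{\partial\Omega}=0$. We call $\vartheta|_{\partial\Omega}$ the wall temperature of $U$. For $U=(y-\bar y,\theta-\bar\theta)$, system (1.1) becomes

$$
\mathcal LU+\mathcal B(U,U)=0,\qquad\vartheta|_{\partial\Omega}=h.\tag{2.1}
$$

Since $H^1\subset L^6$, we have

$$
\|\mathcal B(U,U')\|_{L^2(L^2)}\le C\|U\|_{\mathcal E}\|U'\|_{\mathcal E}.\tag{2.2}
$$

### 2.2. The linearized system and its adjoint

We use the classical regularity theory of the Stokes and heat equations with smooth lower-order terms; see [Tem01].

**Lemma 2.1.** *Consider $\mathcal LU=f$, $U(0)=U_0$, with zero wall temperature.*

1. *For $U_0\in\mathbb X^1$ and $f\in L^2(L^2)$, there is a unique solution, and $\|U\|_{\mathcal E}\le C(\|U_0\|_{\mathbb X^1}+\|f\|_{L^2(L^2)})$.*
2. *For $U_0\in\mathbb X^0$ and $f=0$, one has $\|U(t)\|_{\mathbb X^0}+t^{1/2}\|U(t)\|_{\mathbb X^1}\le C\|U_0\|_{\mathbb X^0}$.*
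3. *If $U_0=0$ and the time derivatives of $f\in\mathcal H^l$ of order less than $l$ vanish at $t=0$, then $\|U\|_{\mathcal H^{l+1}}\le C_l\|f\|_{\mathcal H^l}$.*

The same statements hold, with time reversed, for the adjoint system. Its unknown is $Z=(\varphi,\psi)$, and it reads

$$
\begin{cases}
-\varphi_t-\nu\Delta\varphi-(\bar y\cdot\nabla)\varphi+\sum_j\varphi_j\nabla\bar y_j+\psi\nabla\bar\theta+\nabla\pi=0,\\
-\psi_t-\kappa\Delta\psi-\bar y\cdot\nabla\psi=\varphi\cdot e_N,\\
\nabla\cdot\varphi=0,\qquad Z|_{\partial\Omega}=0.
\end{cases}\tag{2.3}
$$

Applying item 3 repeatedly to $Z$ multiplied by time cut-offs gives

$$
\|Z\|_{C^m([0,t_1-d]\times\overline\Omega)}\le C_md^{-C_m}\|Z(t_1)\|_{\mathbb X^0}.\tag{2.4}
$$

On $\partial\Omega$, we set

$$
\sigma_0=\partial_z\psi,\qquad\sigma_1=\partial_z\varphi,\qquad\sigma_2=\partial_z^2\varphi.
$$

Since $\bar y$ and $Z$ vanish on the wall,

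$$
\nabla\pi=\nu\Delta\varphi=\nu\bigl(\sigma_2+(\Delta z)\sigma_1\bigr)\qquad\text{on }\partial\Omega.\tag{2.5}
$$

Finally, if $\mathcal LU=f$ with wall temperature $h$, then

$$
(U(t_1),Z(t_1))=(U(0),Z(0))+\int_0^{t_1}(f,Z)\,dt+\kappa\int_0^{t_1}\!\!\int_{\partial\Omega}h\sigma_0.\tag{2.6}
$$

## 3. A boundary observability estimate

Let $\Gamma_1\subset\partial\Omega$ be a coordinate disc, or an arc if $N=2$.

**Theorem 3.1.** *Let $q$ be as in Theorem 1.1. Every solution of (2.3) that is smooth on $[0,\tau]\times\overline\Omega$ satisfies*

$$
\|Z(0)\|_{\mathbb X^0}^2\le e^{C/\tau^q}\,\mathcal O,\qquad
\mathcal O:=\int_0^\tau\!\!\int_{\Gamma_1}\bigl(|\sigma_0|^2+|\sigma_1|^2+|\sigma_2|^2\bigr).
$$

We normalize $\pi(t)$ to have mean zero on $\Gamma_1$. Poincaré's inequality and (2.5) then give

$$
\int_0^\tau\!\!\int_{\Gamma_1}\bigl(|\pi|^2+|\nabla\pi|^2\bigr)\le C\mathcal O.\tag{3.1}
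$$

Let $\widetilde\Omega\supset\Omega$ be a smooth domain obtained by pushing the boundary outwards with a small bump compactly supported in $\Gamma_1$.

### 3.1. A general target

*Step 1: Weights.* By [FI96], there is a smooth function $\eta$ that is positive in $\widetilde\Omega$, vanishes on $\partial\widetilde\Omega$, and has no critical point in $\overline\Omega$. For constants $m_0,S\ge1$, set

$$
\rho=e^{m_0\eta},\qquad R=1+\max\rho,\qquad s(t)=S\Bigl(\frac1t+\frac1{\tau-t}\Bigr)^6,
$$

$$
\varrho=e^{s(\rho-R)},\qquad\varrho_*=e^{s(1-R)}\le\varrho.
$$

Then $s\ge S$, $|s'|\le6s^{7/6}$ and $|s''|\le Cs^{4/3}$.

*Step 2: Two Carleman estimates.* We recall the computation of [FI96] in order to keep its boundary terms. With $\hat f=\varrho f$, write

$$
\varrho\Delta f=P_1\hat f+P_2\hat f+s(\Delta\rho)\hat f,\qquad
P_1=\Delta+s^2|\nabla\rho|^2,\quad P_2=-2s\nabla\rho\cdot\nabla-2s\Delta\rho.
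$$

After integration by parts, the interior part of $(P_1\hat f,P_2\hat f)$ has density

$$
s\bigl(2D^2\rho(\nabla\hat f,\nabla\hat f)+\Delta\rho\,|\nabla\hat f|^2\bigr)
+s^3\bigl(2D^2\rho(\nabla\rho,\nabla\rho)-|\nabla\rho|^2\Delta\rho\bigr)\hat f^2+O(s|\hat f||\nabla\hat f|).
$$

Fix $m_0$ large. For large $S$, this density is at least $c(s|\nabla\hat f|^2+s^3\hat f^2)$. On $\partial\Omega\setminus\Gamma_1$, we have $\rho=1$ and $\nabla\rho=|\nabla\rho|n$. The boundary density there is

$$
s|\nabla\rho|\bigl(|\partial_z\hat f|^2+s^2|\nabla\rho|^2\hat f^2-|\nabla_\Gamma\hat f|^2\bigr)+O(s|\hat f||\partial_z\hat f|)\ge-Cs|\nabla_\Gamma\hat f|^2.
$$

Taking $f=\pi$, we obtain at each time

$$
\int_\Omega\varrho^2|\nabla\pi|^2\le\frac Cs\int_\Omega\varrho^2|\Delta\pi|^2+C\varrho_*^2\int_{\partial\Omega}|\nabla\pi|^2+C\int_{\Gamma_1}\varrho^2\bigl(s^2|\pi|^2+|\nabla\pi|^2\bigr).\tag{3.2}
$$

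For $f_t+c\Delta f$, with $c\in\{\nu,\kappa\}$ and $f|_{\partial\Omega}=0$, we add $c^{-1}\partial_t$ to $P_2$ and integrate in time. The new terms are $O(s^{7/3}\hat f^2)$ and can be absorbed. Hence

$$
\iint\varrho^2\bigl(s^3|f|^2+s|\nabla f|^2\bigr)\le C\iint\varrho^2|f_t+c\Delta f|^2+C\int_0^\tau\!\!\int_{\Gamma_1}s\varrho^2|\partial_zf|^2.\tag{3.3}
$$

Set $I=\iint\varrho^2(s^3|Z|^2+s|\nabla Z|^2)$. The divergence of the first equation in (2.3) gives $|\Delta\pi|\le C(|Z|+|\nabla Z|)$. We apply (3.3) to each component of $Z$, and use (2.5), (3.1) and (3.2). This yields

$$
I\le\frac CS\,I+C\int_0^\tau\varrho_*^2\|\Delta\varphi\|_{L^2(\partial\Omega)}^2\,dt+C\mathcal O.\tag{3.4}
$$

*Step 3: The remaining boundary term.* For fixed real $b$, item 3 of Lemma 2.1 applied to $s^b\varrho_*Z$ gives

$$
\|s^b\varrho_*Z\|_{\mathcal H^1}\le C\|s^{b+7/6}\varrho_*Z\|_{\mathcal H^0},\qquad
\|s^b\varrho_*Z\|_{\mathcal H^2}\le C\|s^{b+7/3}\varrho_*Z\|_{\mathcal H^0}.
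$$

Use the first bound with $b=7/24$ and the second with $b=-7/8$. Since $\|\Delta\varphi\|^2_{L^2(\partial\Omega)}\le C\|\varphi\|_{H^2}^{3/2}\|\varphi\|_{H^4}^{1/2}$, Hölder's inequality gives

$$
\int_0^\tau\varrho_*^2\|\Delta\varphi\|_{L^2(\partial\Omega)}^2\,dt\le C\iint s^{35/12}\varrho_*^2|Z|^2\le CS^{-1/12}I.
$$

For $S$ large and independent of $\tau$, (3.4) therefore implies $I\le C\mathcal O$. On $(\tau/4,3\tau/4)$ we have $\varrho\ge e^{-C/\tau^6}$. The energy estimate now proves Theorem 3.1 with $q=6$.

### 3.2. The zero target

We use [HS26, Theorem 4.1]. It states that, in a smooth bounded domain, the system linearized at zero can be driven from any $U_0\in\mathbb X^0$ to zero in a small time $\tau$. The controls are supported in any prescribed open subset, and their $L^2$ norm is at most $Ce^{C/\tau}\|U_0\|_{\mathbb X^0}$.

Apply this in $\widetilde\Omega$, with controls supported outside $\overline\Omega$ and with $U_0$ equal to $Z(0)$ extended by zero. The controlled solution $(\tilde u,\tilde\vartheta)$ is bounded in $L^2(0,\tau;H^1(\widetilde\Omega))$ by $e^{C/\tau}\|Z(0)\|_{\mathbb X^0}$. Testing its equation with the zero extension of $Z$ gives

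$$
-\|Z(0)\|_{\mathbb X^0}^2=\int_0^\tau\!\!\int_{\Gamma_1}\bigl(\nu\tilde u\cdot\sigma_1-\pi\,\tilde u\cdot n+\kappa\tilde\vartheta\sigma_0\bigr).
$$

The trace theorem and (3.1) give Theorem 3.1 with $q=1$ for small $\tau$. Larger $\tau$ follow by restricting the interval. $\square$

## 4. The mean effect of a thermal wave

Fix $x\in\partial\Omega$, a tangent vector $\xi\ne0$, and $\omega\in\mathbb R$. The layer profiles are functions of $\zeta\ge0$ that solve

$$
\begin{cases}
i\omega\Theta-\kappa(\Theta''-|\xi|^2\Theta)=f_1,\\
i\omega V-\nu(V''-|\xi|^2V)+iP\xi+P'n-\Theta e_N=f_2,\\
i\xi\cdot V+V_n'=f_3,\\
V(0)=0,\qquad\Theta(0)=\Theta^0.
\end{cases}\tag{4.1}
$$

Let $a=(|\xi|^2+i\omega/\kappa)^{1/2}$ and $b=(|\xi|^2+i\omega/\nu)^{1/2}$, with positive real parts.

For data in the Schwartz class of the half-line, (4.1) has a unique Schwartz solution, which depends smoothly on $(x,\xi,\omega)$. Indeed, $\Theta$ and the component of $V$ orthogonal to $\xi$ and $n$ solve scalar Dirichlet problems. Eliminating $P$ gives an equation for $(\partial^2-b^2)(\partial^2-|\xi|^2)V_n$, with $V_n(0)$ and $V_n'(0)$ prescribed. It is solved one factor at a time by explicit integrals. The divergence equation then determines $\xi\cdot V$, and the momentum equation determines $P$.

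From now on, $(V,P,\Theta)$ is the solution with $f_1=f_2=f_3=0$ and $\Theta^0=1$. For $r\in\{1,2\}$, define the tangent vector

$$
J_r(x,\xi,\omega)=\frac12\operatorname{Re}\int_0^\infty\Bigl(\frac{\zeta^{r-1}}{(r-1)!}V^{\tan}-\frac{\zeta^{r+1}}{\kappa\,(r+1)!}\,\Theta\,e_N^{\tan}\Bigr)\overline{V_n}\,d\zeta.\tag{4.2}
$$

The two terms are moments of the momentum flux and of the heat flux.

**Theorem 4.1.** *Let $x\in\partial\Omega$ and $r\in\{1,2\}$. If $N=2$ and $\nu=\kappa$, assume that $e_N$ is not tangent at $x$. Then every tangent vector at $x$ is a nonnegative combination of vectors $J_r(x,\xi,\omega)$ with $|\xi|=1$ and $\omega\in\mathbb R$.*

### 4.1. An explicit formula

Let $|\xi|=1$ and $\mathrm{Pr}=\nu/\kappa$. If $N=3$, let $\xi^\perp$ be a unit tangent vector orthogonal to $\xi$. If $N=2$, omit all terms containing it. Write

$$
e_N=g_\parallel\xi+g_\perp\xi^\perp+g_nn,\qquad d=g_n-iag_\parallel.
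$$

Then $\Theta=e^{-a\zeta}$ and $\nu(\partial^2-b^2)(\partial^2-1)V_n=d\,\Theta$. Using convolution on the half-line, put

$$
G=e^{-a\zeta}*e^{-b\zeta},\qquad F=e^{-\zeta}*G,\qquad K=\frac1{(a+1)(a+b)}.
$$

We have $F'=G-F$, and

$$
V_n=\frac{dK}{\nu}F,\qquad V\cdot\xi=iV_n',\qquad V\cdot\xi^\perp=\frac{g_\perp(a+1)K}{\nu}G.
$$

Define

$$
X=\int_0^\infty\frac{\zeta^{r-1}}{(r-1)!}G\overline F\,d\zeta,\qquad
Y=\frac{\mathrm{Pr}}K\int_0^\infty\frac{\zeta^{r+1}}{(r+1)!}e^{-a\zeta}\overline F\,d\zeta.
$$

Substitution in (4.2) shows that $J:=2\nu^2|K|^{-2}J_r$ is given by

$$
J=-|d|^2(\operatorname{Im}X)\,\xi+g_\perp\operatorname{Re}\bigl(\bar d(a+1)X\bigr)\xi^\perp-\operatorname{Re}(\bar dY)\,e_N^{\tan}.\tag{4.3}
$$

We shall use four real functions of $\omega$:

$$
c_0=-\operatorname{Im}X,\quad c_1=2c_0\operatorname{Im}a-\operatorname{Re}Y,\quad
c_2=|a|^2c_0+\operatorname{Im}(\bar aY),\quad c_3=\operatorname{Im}(\bar aX).
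$$

Changing the sign of $\omega$ conjugates $a$, $b$, $X$ and $Y$. Thus $c_1$ is even, while $c_0,c_2,c_3$ are odd. When $g_\perp=0$, (4.3) reduces to

$$
J=\bigl(c_0g_n^2+c_1g_ng_\parallel+c_2g_\parallel^2\bigr)\xi.\tag{4.4}
$$

The integrals are explicit. Let $S_j$ be the sum of all monomials of degree $j$ in three variables. Differentiating the Laplace transform of $\overline F$ gives

$$
H_j(p):=\int_0^\infty\frac{\zeta^j}{j!}e^{-p\zeta}\overline F\,d\zeta=x_1x_2x_3\,S_j(x_1,x_2,x_3),
$$

where $(x_1,x_2,x_3)=\bigl((p+1)^{-1},(p+\bar a)^{-1},(p+\bar b)^{-1}\bigr)$. Consequently,

$$
X=\frac{H_{r-1}(a)-H_{r-1}(b)}{b-a},\qquad Y=\mathrm{Pr}\,(a+1)(a+b)H_{r+1}(a).\tag{4.5}
$$

The quotient is interpreted by continuity when $a=b$.

### 4.2. Slow and fast waves

*Small frequencies.* At $\omega=0$, we have $G=\zeta e^{-\zeta}$ and $F=\frac12\zeta^2e^{-\zeta}$. Hence $X(0)>0$, $Y(0)>0$ and $c_1(0)<0$.

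To first order in $\omega$, the functions $G$ and $F$ are multiplied by $1-i\zeta(1+\mathrm{Pr})\omega/(4\nu)$ and $1-i\zeta(1+\mathrm{Pr})\omega/(6\nu)$, respectively. Therefore

$$
X=X(0)\Bigl(1-i\frac{(r+3)(1+\mathrm{Pr})}{24\nu}\,\omega\Bigr)+O(\omega^2).
$$

In particular, $c_0>0$ and $c_3<0$ for small $\omega>0$. For $r=2$, we find $X(0)=3/8$ and

$$
\bar aY=\frac{5\,\mathrm{Pr}}8\Bigl(1+i\frac{3-4\,\mathrm{Pr}}{4\nu}\,\omega\Bigr)+O(\omega^2).
$$

Thus

$$
c_2=\frac{5(1-\mathrm{Pr})(1+8\,\mathrm{Pr})}{64\nu}\,\omega+O(\omega^2)\qquad(r=2).\tag{4.6}
$$

*Large frequencies.* Set $L=(\omega/\kappa)^{1/2}$, $\beta=\mathrm{Pr}^{-1/2}$, $B=1+\beta^2$ and $\varpi=(1+i)/\sqrt2$. As $\omega\to+\infty$, we have $a/L\to\varpi$ and $b/L\to\beta\varpi$. Put

$$
\mathsf u=\frac{1+i}2,\qquad\mathsf v=\frac{1+i\beta}B,\qquad\mathsf w=\frac{\beta+i}B.
$$

By (4.5), $L^{r+3}X\to X_\infty$ and $L^{r+2}Y\to Y_\infty$, where

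$$
X_\infty=\frac{\bar\varpi^{\,r+3}\mathsf u}{\beta-1}\Bigl(\mathsf v\,S_{r-1}(1,\mathsf u,\mathsf v)-\frac{\mathsf w}{\beta^2}S_{r-1}\bigl(\tfrac1\beta,\tfrac{\mathsf u}\beta,\mathsf w\bigr)\Bigr),
$$

$$
Y_\infty=\frac{1+\beta}{\beta^2}\,\bar\varpi^{\,r+2}\,\mathsf u\mathsf v\,S_{r+1}(1,\mathsf u,\mathsf v).
$$

For $r=1$, expansion gives

$$
-\operatorname{Im}X_\infty=\frac{(1+\beta)^2}{2\beta^2B},\qquad
\operatorname{Im}(\bar\varpi Y_\infty)=-\frac{(1+\beta)^2(11+4\beta^2+\beta^4)}{4\beta^2B^3}.
$$

It follows that

$$
c_0=O(L^{-4}),\qquad c_1=O(L^{-3}),\qquad L^2c_2\to\frac{(1+\beta)^2(\beta^4-9)}{4\beta^2B^3}\qquad(r=1).\tag{4.7}
$$

For $r=2$, it gives

$$
-\operatorname{Im}X_\infty=\frac{(1+\beta)(3B^2+\beta B+4\beta^2)}{2\sqrt2\,\beta^3B^2},
$$

$$
\operatorname{Re}Y_\infty=\frac{(1+\beta)(-5+35\beta+15\beta^2+35\beta^3+5\beta^4+21\beta^5+\beta^6+5\beta^7)}{4\beta^2B^4}.
$$

Hence

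$$
L^4c_1\to\frac{(1+\beta)(6+7\beta-3\beta^2-9\beta^3+17\beta^4+\beta^5+11\beta^6+\beta^7+\beta^8)}{4\beta^3B^4}>0\qquad(r=2).\tag{4.8}
$$

The limit is positive because $3\beta^2+9\beta^3$ is less than $6+7\beta$ when $\beta\le1$, and less than $17\beta^4$ when $\beta\ge1$.

*The case $r=1$, $\mathrm{Pr}=1/3$.* This is the only case in which the limit in (4.7) vanishes. Take $\omega=9\nu$, so that $a=\sqrt{1+3i}$ and $b=\sqrt{1+9i}$. Formula (4.5) gives $X\approx0.01563-0.01121i$ and $Y\approx0.06251+0.05943i$. With errors below $10^{-4}$,

$$
c_0=0.0112,\qquad c_1=-0.0392,\qquad c_2=0.0562.
$$

In particular,

$$
c_0>0,\qquad4c_0c_2>0.0024>0.0016>c_1^2.\tag{4.9}
$$

### 4.3. Proof of Theorem 4.1

A proper convex cone in a finite-dimensional space lies in a closed half-space. It is therefore enough to show that a tangent vector $\sigma$ with $\sigma\cdot J\le0$ for all $(\xi,\omega)$ must vanish.

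If $e_N^{\tan}=0$, then $J=c_0\xi$ for every unit $\xi$, and the conclusion is immediate. Otherwise, let $e=e_N^{\tan}/|e_N^{\tan}|$. When $N=3$, complete it to an orthonormal tangent basis $(e,e^\perp)$. If $N=3$ and $g_n=0$, formula (4.3) with $\xi=e\cos\gamma+e^\perp\sin\gamma$ gives

$$
J\cdot e=\cos\gamma\,(c_2-c_3\sin^2\gamma),\qquad J\cdot e^\perp=c_3\sin\gamma\cos^2\gamma.\tag{4.10}
$$

*Step 1: $J\cdot e$ takes both signs.* For $\xi=e$, (4.4) gives

$$
J(e,\pm\omega)\cdot e=\pm\bigl(c_0g_n^2+c_2g_\parallel^2\bigr)+c_1g_ng_\parallel,\qquad g_\parallel>0,
$$

with the coefficients evaluated at $\omega$. There are three cases.

- If $r=1$, the two values have opposite signs for a suitable $\omega$. This follows from (4.7) when $\mathrm{Pr}\ne1/3$, and from (4.9) when $\mathrm{Pr}=1/3$.
- If $r=2$ and $g_n\ne0$, their sum is $2c_1g_ng_\parallel$. It changes sign, by $c_1(0)<0$ and (4.8).
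- If $r=2$ and $g_n=0$, then $J\cdot e$ is odd in $\omega$. It is not identically zero, by (4.6) when $\nu\ne\kappa$, and by (4.10) and $c_3\not\equiv0$ when $N=3$.

This completes the proof for $N=2$.

*Step 2: The second direction for $N=3$.* The set of vectors $J$ is invariant under the reflection $e^\perp\mapsto-e^\perp$. Adding the inequality $\sigma\cdot J\le0$ to its reflection gives $(\sigma\cdot e)(J\cdot e)\le0$. By Step 1, $\sigma\cdot e=0$.

By the same symmetry, it remains to check that $J\cdot e^\perp\not\equiv0$. If $g_n\ne0$, the choice $\xi=e^\perp$ gives $J\cdot e^\perp=c_0g_n^2$. If $g_n=0$, we use (4.10). $\square$

**Corollary 4.2.** *Under the assumptions of Theorem 1.1, there is a coordinate disc $\Gamma'\Subset\Gamma_0$ with the following property. For each $r\in\{1,2\}$, there are finitely many smooth phases $\Phi_j$ with $\nabla_\Gamma\Phi_j\ne0$, and frequencies $\omega_j\ne0$ with distinct absolute values, such that the fields $J^j(x)=J_r(x,\nabla_\Gamma\Phi_j(x),\omega_j)$ satisfy*

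$$
\sum_jm_j(x)J^j(x)=0,\qquad v=\sum_j\ell_j(x)[v]\,J^j(x)
$$

*for all $x\in\overline{\Gamma'}$ and all $v$ tangent at $x$. Here the $m_j$ are smooth and positive, and the linear forms $\ell_j(x)$ are smooth in $x$.*

*Proof.* Choose $x_0\in\Gamma_0$ at which Theorem 4.1 applies, and a finite positively spanning family there. Positive spanning survives small perturbations, so we may arrange the conditions on the $\omega_j$. Choose phases with the corresponding gradients at $x_0$.

Near $x_0$, the $J^j$ span the tangent space, which gives the $\ell_j$. There are also constants $m_j^0>0$ with $\sum_j m_j^0J^j(x_0)=0$. Take $m_j=m_j^0-\ell_j[\sum_im_i^0J^i]$ and shrink the disc. $\square$

## 5. Approximate controllability at second order

Fix a disc $\Gamma_1\Subset\Gamma'$. Choose compact sets

$$
[\tau/4,\tau/2]\times\overline{\Gamma_1}\subset\Sigma_2\subset\Sigma_1\subset\Sigma_0\subset(\tau/8,5\tau/8)\times\Gamma',
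$$

with margins between them that are fixed in space and proportional to $\tau$ in time.

Throughout this section, $\lambda\ge\exp(C_*/\tau^q)$, where $C_*$ is a large fixed constant. In particular, $\tau^{-l}\le C_l\lambda$ for every $l$. A family of smooth functions is *of class $k$* if

$$
\|\partial^\alpha f\|_{L^\infty}\le C_\alpha\lambda^{k(1+|\alpha|)}
$$

for all space-time multi-indices $\alpha$. We write $O(\lambda^{-\infty})$ for a quantity bounded by $C_M\lambda^{-M}$ for every $M$. All constants are independent of $\lambda$, of the time interval, and of the datum $U_0$ below.

**Theorem 5.1.** *There exists $k_*\ge1$ such that, whenever $\|U_0\|_{\mathbb X^1}\le1$, one can find $W=(w,\vartheta)$ and $h_2$, both of class $k_*$, with the following properties.*

1. *The function $W$ vanishes for $t\notin(\tau/8,5\tau/8)$, and $\mathcal LW=O(\lambda^{-\infty})$ uniformly.*
2. *The wall temperature of $W$ and the function $h_2$ are supported in $\Sigma_0$.*
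3. *The solution of $\mathcal LU_2=-\mathcal B(W,W)$, $U_2(0)=U_0$, with wall temperature $h_2$, satisfies $\|U_2(\tau)\|_{\mathbb X^1}\le C\lambda^{-2}$.*

We test against solutions $Z$ of (2.3) on $(0,3\tau/4)$ with $\|Z(3\tau/4)\|_{\mathbb X^0}\le1$. By (2.4),

$$
\|Z\|_{C^m([0,5\tau/8]\times\overline\Omega)}\le C_m\lambda\qquad\text{for every }m.\tag{5.1}
$$

We write $\langle F,\sigma_i\rangle=\int\!\!\int_{\partial\Omega}F\cdot\sigma_i$ and

$$
Q(W,W';Z)=\iint\bigl((w\cdot\nabla)\varphi\cdot w'+(w\cdot\nabla\psi)\,\vartheta'\bigr).
$$

If $w$ is divergence free, this equals $-\int(\mathcal B(W,W'),Z)\,dt$.

### 5.1. The adjoint state near the wall

By a *lower-order expression* we mean a linear differential expression in $(t,x')$, with smooth coefficients, of $\sigma_0,\dots,\sigma_{r-1}$.

**Lemma 5.2.** *Let $r\in\{1,2\}$. Then $\sigma_r\cdot n$ is a lower-order expression. Near the wall, and for $t\le5\tau/8$, one can write $Z=Z^\flat+Z^\sharp$, where $Z^\flat$ is a polynomial in $z$ whose coefficients are lower-order expressions, and*

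$$
\partial_i\varphi^\sharp=\frac{z^{r-1}}{(r-1)!}\,n_i\,\sigma_r^{\tan}+O(\lambda z^r),\qquad
\nabla\psi^\sharp=-\frac{z^{r+1}}{\kappa(r+1)!}\,(e_N\cdot\sigma_r^{\tan})\,n+O(\lambda z^{r+2}).
$$

*Proof.* Incompressibility expresses $n\cdot\partial_z\varphi$ through tangential derivatives of $\varphi$. Differentiating $r-1$ times in $z$ proves the first claim.

The equation for $\psi$ has the form $\kappa\partial_z^2\psi=-e_N\cdot\varphi+\mathcal D\psi$, where $\mathcal D$ contains at most one normal derivative. By induction, $\partial_z^j\psi|_{z=0}$ is a lower-order expression for $j\le r+1$. The same is true of $\kappa\partial_z^{r+2}\psi|_{z=0}+e_N\cdot\sigma_r^{\tan}$.

Expand $\varphi$ to order $r$ and $\psi$ to order $r+2$ in $z$, and collect the lower-order expressions in $Z^\flat$. Estimate (5.1) bounds the remainders. $\square$

### 5.2. Realizing one boundary action

**Lemma 5.3.** *Let $r\in\{1,2\}$ and $k\ge1$. Let $F$ be a vector field of class $k$ supported in $\Sigma_r$, and set $\mu=\lambda^{2k+4}$. There exist $W$ and $G_0,\dots,G_{r-1}$, of a class $k'$ depending only on $k$, such that*

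$$
Q(W,W;Z)=\langle F,\sigma_r\rangle+\sum_{i<r}\langle G_i,\sigma_i\rangle+O(\lambda^{-3}).\tag{5.2}
$$

*The function $W$ satisfies item 1 of Theorem 5.1. Its wall temperature and the $G_i$ are supported in $\Sigma_{r-1}$. Moreover,*

$$
W=\sum_j\operatorname{Re}\bigl(e^{i\omega_j\mu^2t}W^j\bigr)+O(\lambda^{-\infty}),\qquad
\|\partial_t^lW^j\|_{L^\infty}\le C_l\,\mu^4\lambda^{kl}.\tag{5.3}
$$

*Proof.* By Lemma 5.2, the normal part of $F$ can be absorbed into the $G_i$ after integration by parts. We therefore assume that $F$ is tangential.

*Step 1: The amplitudes.* Let $\chi$ be a cut-off equal to one on $\Sigma_r$ and supported in $\Sigma_{r-1}$. With the notation of Corollary 4.2, set

$$
A_j=\chi\,\bigl(C_0\lambda^km_j+\ell_j[F]\bigr)^{1/2}.
$$

We choose $C_0$ so that the expression under the root is at least $\lambda^k$. Then

$$
\sum_jA_j^2J^j=F,\qquad\|\partial^\alpha A_j\|_{L^\infty}\le C_\alpha\lambda^{k/2+k|\alpha|}.\tag{5.4}
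$$

*Step 2: The layer expansion.* For each $j$, we seek the velocity, pressure and temperature in the form

$$
\mu^{(r+4)/2}e^{i\omega_j\mu^2t+i\mu\Phi_j(x')}\sum_{l\ge0}\mu^{-l}\bigl(\mu^{-2}V_{j,l},\ \mu^{-1}P_{j,l},\ \Theta_{j,l}\bigr)(t,x',\mu z).\tag{5.5}
$$

Insert (5.5) into the linearized system, and expand the coefficients in powers of $z=\zeta/\mu$. At order $l$ we obtain (4.1), with $\xi=\nabla_\Gamma\Phi_j$, $\omega=\omega_j$, and sources determined by the earlier profiles. The curvature and the target enter only through these sources.

We impose $\Theta_{j,0}|_{\zeta=0}=A_j$ and $\Theta_{j,l}|_{\zeta=0}=0$ for $l\ge1$. The leading profile is then $A_j(V,P,\Theta)$.

Each derivative of a profile in $(t,x')$ comes with at least one factor $\mu^{-1}$. By induction, the $l$-th profile is a sum of terms $\partial^\alpha A_j$, $|\alpha|\le l$, multiplied by fixed functions that are smooth in $(t,x')$ and Schwartz in $\zeta$. By (5.4), the $l$-th term of the sum in (5.5) gains a factor $(\lambda^k/\mu)^l\le\lambda^{-4l}$ over the bound for the leading term.

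We sum the series by Borel's procedure: the term $l\ge1$ is kept only when $\lambda\ge\lambda_l$, where $\lambda_l$ increases sufficiently fast. We then multiply by a fixed cut-off in $z$, take real parts, and sum over $j$. Call the resulting velocity and temperature $W^\circ$.

The velocity of $W^\circ$ vanishes on the wall. The residuals of all the equations, including the divergence, are $O(\lambda^{-\infty})$ in every $C^m$ norm. The divergence has mean zero. We remove it by solving, at each time, a stationary Stokes problem with zero boundary values and this prescribed divergence. The correction is $O(\lambda^{-\infty})$ in every $C^m$ norm and vanishes at times when $W^\circ$ does.

This defines $W$. The support properties and (5.3) follow from the construction. Since $\|W\|_{C^m}\le C_m\mu^{4+2m}$, its class depends only on $k$.

*Step 3: The quadratic effect.* We may replace $W$ by $W^\circ$ in $Q$, up to $O(\lambda^{-\infty})$.

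In $Q(W^\circ,W^\circ;Z^\flat)$, integrate in $z$ and then integrate by parts in $(t,x')$. The result is exactly $\sum_{i<r}\langle G_i,\sigma_i\rangle$. The $G_i$ are derivatives of $z$-integrals of quadratic expressions in $W^\circ$. They are therefore supported in $\Sigma_{r-1}$ and of a class depending only on $k$.

In $Q(W^\circ,W^\circ;Z^\sharp)$, use Lemma 5.2 and set $z=\zeta/\mu$. The momentum term carries the factor $\mu^{-4}\mu^{-r}$, and the heat term carries $\mu^{-2}\mu^{-(r+2)}$. Both cancel the squared prefactor $\mu^{r+4}$ of (5.5). The higher profiles, the Taylor remainders and the variation of the volume element contribute

$$
O(\lambda^{2k+1}/\mu)=O(\lambda^{-3}).
$$

The remaining products of leading profiles oscillate in time with frequencies $(\omega_i\pm\omega_j)\mu^2$. When this frequency is nonzero, one integration by parts in $t$ bounds the term by $O(\lambda^{2k+1}/\mu^2)$. It vanishes only when a wave is paired with its own conjugate. By (4.2) and (5.4), these pairs give

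$$
\sum_j\langle A_j^2J^j,\sigma_r\rangle=\langle F,\sigma_r\rangle.
$$

This proves (5.2). $\square$

### 5.3. Proof of Theorem 5.1

*Step 1: The required boundary actions.* Apply Theorem 3.1 on $(\tau/4,\tau/2)$, together with the energy estimate on $(0,\tau/4)$. For $C_*$ large,

$$
|(U_0,Z(0))|\le\lambda\,\|(\sigma_0,\sigma_1,\sigma_2)\|_{L^2((\tau/4,\tau/2)\times\Gamma_1)}.
$$

The Hahn–Banach and Riesz theorems represent $-(U_0,Z(0))$ as $\sum_{i=0}^2\langle F_i,\sigma_i\rangle$, with $\|F_i\|_{L^2}\le\lambda$.

Mollify the $F_i$ in the coordinates $(t,x')$ at scale $\lambda^{-5}$. The new functions, still denoted by $F_i$, are of class $9$ and supported in $\Sigma_2$. By (5.1),

$$
(U_0,Z(0))+\sum_{i=0}^2\langle F_i,\sigma_i\rangle=O(\lambda^{-3}).\tag{5.6}
$$

*Step 2: Two families of waves.* Apply Lemma 5.3 with $r=2$ to $F_2$. This gives $W_{\rm slow}$, $G_0$ and $G_1$, of some class $k_1\ge9$.

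Next, apply the lemma with $r=1$ and $k=k_1$ to $F_1-G_1$, which is supported in $\Sigma_1$. This gives $W_{\rm fast}$ and $G_0'$. Set

$$
W=W_{\rm slow}+W_{\rm fast},\qquad h_2=\kappa^{-1}(F_0-G_0-G_0').
$$

These functions have a fixed class $k_*$ and satisfy items 1 and 2.

Consider the cross terms between the two families in $Q(W,W;Z)$. By (5.3), they oscillate in time at frequencies of order $\lambda^{4k_1+8}$. Each time derivative of the other factors costs at most $C\lambda^{k_1}$. Repeated integration by parts shows that the cross terms are $O(\lambda^{-\infty})$. Therefore

$$
Q(W,W;Z)+\kappa\langle h_2,\sigma_0\rangle=\sum_{i=0}^2\langle F_i,\sigma_i\rangle+O(\lambda^{-3}).\tag{5.7}
$$

*Step 3: Conclusion.* Combining (2.6), (5.6) and (5.7) gives $\|U_2(3\tau/4)\|_{\mathbb X^0}\le C\lambda^{-3}$. The evolution is free after that time. By item 2 of Lemma 2.1,

$$
\|U_2(\tau)\|_{\mathbb X^1}\le C\tau^{-1/2}\lambda^{-3}\le C\lambda^{-2}.\qquad\square
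$$

## 6. Proof of the nonlinear controllability result

### 6.1. One step of the iteration

**Proposition 6.1.** *Given $m$ and $\alpha<1/2$, there exist $\delta,C_1>0$ with the following property. If*

$$
\|U^0\|_{\mathbb X^1}\le\varepsilon\le\exp(-C_1/\tau^q),
$$

*there is $h\in C_c^\infty((0,\tau)\times\Gamma')$ such that (2.1), with $U(0)=U^0$, has a solution satisfying*

$$
\|h\|_{C^m}\le\varepsilon^\alpha,\qquad\|U\|_{\mathcal E}\le C\varepsilon^{3/8},\qquad\|U(\tau)\|_{\mathbb X^1}\le\varepsilon^{1+\delta}.
$$

*Proof.* Choose $\delta>0$ so that $24k_*\delta\le1$ and $k_*(1+m)\delta<\frac12-\alpha$. Set $\lambda=\varepsilon^{-\delta}$. If $C_1\ge C_*/\delta$, we may apply Theorem 5.1 to $U_0=U^0/\varepsilon$.

Lifting $h_2$ to $\Omega$ and using Lemma 2.1 gives $\|W\|_{\mathcal E}+\|U_2\|_{\mathcal E}\le C\lambda^{3k_*}$. Define

$$
U_{\rm app}=\varepsilon^{1/2}W+\varepsilon U_2,
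$$

and let $h$ be its wall temperature. Then $U_{\rm app}(0)=U^0$ and $\|U_{\rm app}\|_{\mathcal E}\le C\varepsilon^{3/8}$. Moreover,

$$
\|h\|_{C^m}\le C\varepsilon^{1/2-k_*(1+m)\delta}.
$$

The terms of order $\varepsilon$ cancel in (2.1), leaving the residual

$$
\mathcal R=\varepsilon^{1/2}\mathcal LW+\varepsilon^{3/2}\bigl(\mathcal B(W,U_2)+\mathcal B(U_2,W)\bigr)+\varepsilon^2\mathcal B(U_2,U_2).
$$

Use $\mathcal LW=O(\lambda^{-M})$ with $M\ge1/\delta$, together with (2.2). We obtain

$$
\|\mathcal R\|_{L^2(L^2)}\le C\varepsilon^{3/2}\lambda^{6k_*}\le C\varepsilon^{5/4}.
$$

We seek $U=U_{\rm app}+D$, where $D$ has zero initial and boundary values and solves

$$
\mathcal LD=-\mathcal R-\mathcal B(U_{\rm app},D)-\mathcal B(D,U_{\rm app})-\mathcal B(D,D).
$$

For small $\varepsilon$, Lemma 2.1 and (2.2) make this a contraction on a ball of radius $C\varepsilon^{5/4}$ in $\mathcal E$. Since $W(\tau)=0$,

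$$
\|U(\tau)\|_{\mathbb X^1}\le C\bigl(\varepsilon\lambda^{-2}+\varepsilon^{5/4}\bigr)\le C\varepsilon^{1+2\delta}.
$$

Because $\tau\le1$, increasing $C_1$ makes $\varepsilon$ small enough to absorb the constants in the bounds for $h$ and $U(\tau)$. $\square$

### 6.2. Proof of the main result

*Proof of Theorem 1.1.* We may assume that $\varepsilon>0$. With $\delta$ and $C_1$ from Proposition 6.1, set

$$
\rho=(1+\delta)^{-1/q},\qquad\tau_j=T(1-\rho)\rho^j,\qquad\varepsilon_j=\varepsilon^{(1+\delta)^j}.
$$

The $\tau_j$ add up to $T$. Take $C=C_1(1-\rho)^{-q}$. The hypothesis on $\varepsilon$ then gives

$$
\varepsilon_j\le\exp(-C_1/\tau_j^q)\qquad\text{for every }j.
$$

We can therefore apply Proposition 6.1 on consecutive intervals of lengths $\tau_j$. At the start of the $j$-th interval, the deviation from the target has $\mathbb X^1$ norm at most $\varepsilon_j$.

The controls have disjoint compact supports in time, and their $C^m$ norms are at most $\varepsilon_j^\alpha\to0$. Their sum $h$ thus belongs to $C^m([0,T]\times\partial\Omega)$ and satisfies $\|h\|_{C^m}\le\varepsilon^\alpha$.

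The $\mathcal E$ norms of the successive solutions are at most $C\varepsilon_j^{3/8}$, which is summable. The concatenated solution belongs to $C([0,T];H^1)\cap L^2(0,T;H^2)$ and tends to zero in $H^1$ as $t\uparrow T$. This proves (1.2). $\square$

### 6.3. Optimality of the exponent

**Proposition 6.2.** *Let $\Omega$ be the unit ball of $\mathbb R^3$, let the target be zero, and fix $T>0$. There exist $\varphi\in\mathbf V$ and $c>0$ such that, for small $\varepsilon$, every control driving a strong solution from $(\varepsilon\varphi,0)$ to zero at time $T$ satisfies $\|h\|_{L^\infty}\ge c\,\varepsilon^{1/2}$.*

*Proof.* Choose $f$ so that $x_1f(|x|)$ is a Dirichlet eigenfunction of $-\Delta$, with eigenvalue $\Lambda$. Set $\varphi=f(|x|)(-x_2,x_1,0)$. This field is divergence free and orthogonal to $e_3$, and it satisfies $-\Delta\varphi=\Lambda\varphi$. Hence

$$
\frac d{dt}\bigl(e^{\nu\Lambda t}(y,\varphi)\bigr)=e^{\nu\Lambda t}\int_\Omega(y\cdot\nabla)\varphi\cdot y.
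$$

If $y(T)=0$, it follows that $\varepsilon\le C\|y\|_{L^2(L^2)}^2$. The maximum principle gives $\|\theta\|_{L^\infty}\le\|h\|_{L^\infty}$. The energy estimate for $y$ then yields $\varepsilon\le C(\varepsilon^2+\|h\|_{L^\infty}^2)$, which proves the claim. $\square$
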